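\documentclass{amsart}
\usepackage[british]{babel}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\corr}{\operatorname{corr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Facets and the decay of correlations]{Facets and the decay of correlations in periodic convex height models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a periodic dimer model, correlations decay exponentially at the slopes where the surface tension has a cusp, and like a power at all other non-frozen slopes. We prove an alternative of this kind for every integer-valued Lipschitz height function on the square grid with periodic convex interactions, assuming neither integrability nor symmetry. At a cusp the correlations decay exponentially. In the absence of a cusp they cannot decay faster than a universal power of the distance. We identify the facet of the free energy with the Wulff shape of the vortex correlations, and show that facets survive small changes of the interaction and can only close continuously. The proofs rest on inequalities of Griffiths and Simon--Lieb type for log-concave flows.
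\end{abstract}
\maketitle

\section{Introduction}

A dimer configuration of a bipartite planar graph can be read as an integer flow from the white to the black vertices, and hence as the gradient of a height function on the faces. For doubly periodic weights, Kenyon, Okounkov and Sheffield \cite{KOS} sort the ergodic Gibbs measures into \emph{frozen}, \emph{rough} and \emph{smooth} ones. Away from the frozen slopes the alternative is sharp. If the surface tension has a cusp at the slope of the measure, dimer-dimer correlations decay exponentially. If it does not, they decay like a power. Johansson and Mason \cite{JM} describe how the first behaviour gives way to the second in the two-periodic model, and they compare this with the sharp transition expected in other two-dimensional systems.

These results come from Kasteleyn's determinants. Dimers belong, however, to a much larger family, the height functions with periodic convex interactions. For this family Sheffield \cite{She} has classified the Gibbs measures, but there are no formulas for the correlations. This article shows that convexity alone forces a sharp alternative.

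\begin{theorem}\label{thm:intro}
Consider an integer-valued Lipschitz height function on the square grid with convex nearest-neighbour interactions of arbitrary period, and its ergodic Gibbs measure at an interior slope. If the surface tension has a cusp there, gradient correlations decay exponentially. Otherwise they are not $O(\dist^{-\alpha})$, where $\alpha$ is an absolute constant. Having a cusp is an open condition on the interactions.
\end{theorem}

The precise statements are Theorems \ref{thm:main} and \ref{thm:facet}. In particular, no model of this class has stretched exponential decay, and the area of a facet cannot jump to zero at a roughening transition.

As general background, the roughening transition was first established by Fr\"ohlich and Spencer \cite{FS}. The result closest to ours is the dichotomy of Lammers \cite{Lam}: at zero slope, for even super-Gaussian potentials on graphs with the symmetries of the square lattice, either covariances decay exponentially or the variance grows at least logarithmically. The correlation length is related to that of the dual spin model in \cite{Lam2}, and to the surface tension in work of Durand and Lammers described in \cite[Section 1.1]{Lam}. Where it applies, that dichotomy says more than ours. Its proof uses the FKG inequality for the absolute value of the height and Russo--Seymour--Welsh theory, and neither is available for general periodic weights. For the XY model, van Engelenburg and Lis \cite{vEL} connect delocalisation with slow decay by switching paths between two copies. For weakly interacting dimers, the rough-frozen transition is analysed by renormalisation in \cite{GMRT}.

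\subsection{Definition of the model}
Orient the edges of $\Z^2$ to the right and upwards, and let $\vec e$ be the unit vector of the edge $e$. We write $|\cdot|$ for the maximum norm. Fix a period $N$, put $\LL=N\Z^2$, and let $[z]\in\LL$ be obtained by rounding the coordinates of $z$ down.

Each edge carries a weight $w_e:\Z\to[0,\infty)$ whose support is a finite interval $\{a_e,\dots,b_e\}$ and which satisfies $w_e(j)^2\ge w_e(j-1)w_e(j+1)$. The weights are $\LL$-periodic. A \emph{flow} $J$ is an integer function on the edges, and $\dv J(x)$ is its net outflow at $x$. It is \emph{admissible} if $a_e\le J_e\le b_e$ for all $e$. A \emph{configuration} is an admissible flow with $\dv J=0$. It has a height function $h$ on the faces, with $J_e=h(\text{left of }e)-h(\text{right of }e)$.

Examples are domino tilings with periodic weights (subtract a periodic reference matching), square ice in a periodic field, uniform $M$-Lipschitz functions, and solid-on-solid or discrete Gaussian models with bounded gradients and periodic coefficients and shifts.

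For a finite $\Lambda\subset\Z^2$ let $E(\Lambda)$ be the set of edges meeting $\Lambda$ and $\partial\Lambda$ its outer vertex boundary. Put $\Lambda_n=[-n,n]^2\cap\Z^2$. Given a configuration $\omega$, let $\Omega^\omega_\Lambda(m)$ be the set of admissible flows with divergence $m$ that equal $\omega$ off $E(\Lambda)$. For a set $\cS$ of such flows put
\[
Z(\cS)=\sum_{J\in\cS}\prod_{e\in E(\Lambda)}w_e(J_e).
\]
A measure on configurations is \emph{Gibbs} if, given $J=\omega$ off $E(\Lambda)$, its law on $\Omega^\omega_\Lambda(0)$ is proportional to $Z$.

The \emph{slope} of an $\LL$-invariant measure $\nu$ is $s(\nu)=N^{-2}\sum_e\E_\nu[J_e]\,\vec e$, where $e$ runs over a fundamental domain. This is the mean gradient of $h$ turned by a right angle. The free energy $\mathfrak f(\nu)$ is $-N^{-2}\sum_e\E_\nu\log w_e(J_e)$ minus the entropy per vertex. The \emph{surface tension} $\sigma(s)$ is the minimum of $\mathfrak f$ at slope $s$.

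Let $U$ be the open set of slopes of periodic real divergence-free flows $J^*$ with $a_e<J^*_e<b_e$ for all $e$. These are the \emph{interior} slopes. We use the following facts from \cite[Chapters 6, 8 and 9]{She}, valid for $s\in U$.
\begin{itemize}
\item There is a unique ergodic Gibbs measure $\mu_s$ of slope $s$, and it is tail trivial.
\item The function $\sigma$ is strictly convex on $U$. For $B$ in the subdifferential $\partial\sigma(s)$, the measure $\mu_s$ is the only minimiser of $\mathfrak f(\nu)-B\cdot s(\nu)$.
\item Large tori give the same surface tension.
\end{itemize}
Since $\mathfrak f$ is lower semicontinuous, $\mu_s$ depends continuously on $s$ and on the weights (with fixed supports). For the same reason, if $B\in\partial\sigma(s)$, the measures on $\Z^2/n\LL$ with weights $w_e(j)e^{jB\cdot\vec e}$ converge locally to $\mu_s$.

We say that $\sigma$ has a \emph{cusp} at $s$ if $\partial\sigma(s)$ has non-empty interior. The set $\partial\sigma(s)$ is then a \emph{facet} of the Legendre transform of $\sigma$. For dimers, $B$ is the magnetic field and these facets are the holes of the amoeba.

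\subsection{Vortices and the main theorems}
Fix $s\in U$. Write $\mu=\mu_s$, $\E=\E_\mu$ and $\corr(e,f)=\Cov_\mu(J_e,J_f)$. For dominoes this is, up to sign, the dimer-dimer correlation. The role of the inverse Kasteleyn matrix is taken by the correlation of a vortex at $x$ and an antivortex at $y$. For an event $\cS$ depending on finitely many edges, define
\[
G^\omega_\Lambda(x,y;\cS)=\frac{Z(\Omega^\omega_\Lambda(\delta_x-\delta_y)\cap\cS)}{Z(\Omega^\omega_\Lambda(0))},\qquad
G(x,y;\cS)=\lim_{n\to\infty}\E\,G^\omega_{\Lambda_n}(x,y;\cS).
\]
The limit exists by Lemma \ref{lem:limit}. We omit $\cS$ when it is the whole space, and we put $G_B(x,y;\cS)=e^{B\cdot(y-x)}G(x,y;\cS)$. Constants $C,c>0$ may depend on the weights and on $s$. \emph{Absolute} constants depend on nothing.

\begin{theorem}\label{thm:main}
There is an absolute constant $\alpha$ such that, for all weights as above and all $s\in U$, the following are equivalent.
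\begin{enumerate}
\item[(i)] The surface tension has a cusp at $s$.
\item[(ii)] $G(x,y)G(y,x)\le Ce^{-c|x-y|}$ for all $x,y$.
\item[(iii)] $|\corr(e,f)|\le Ce^{-c\dist(e,f)}$ for all $e,f$.
\item[(iv)] $|\corr(e,f)|\le C(1+\dist(e,f))^{-\alpha}$ for all $e,f$.
\end{enumerate}
When they hold, $s\in N^{-1}\Z^2$, and $J-\E J$ is the gradient of a stationary field with finite variance and exponentially decaying covariances.
\end{theorem}

\begin{theorem}\label{thm:facet}
For every $s\in U$,
\begin{equation}\label{eq:wulff}
\partial\sigma(s)=\{B\in\R^2: G_B(0,v)\le1\text{ for all }v\in\LL\}.
\end{equation}
Let $w^{(n)}\to w$ be weights with the same period and supports, and with surface tensions $\sigma_n$. Then every compact subset of the interior of $\partial\sigma(s)$ lies in $\partial\sigma_n(s)$ for large $n$. The area of $\partial\sigma_n(s)$ converges to that of $\partial\sigma(s)$.
\end{theorem}

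\section{Results on the vortex correlations}

In this section we state the five propositions behind the theorems. The first collects the correlation inequalities. A \emph{linear statistic} is a finite sum $X(J)=\sum_eA(e)(J_e-\E J_e)$.

\begin{proposition}\label{prop:ineq}
We have $0<G(x,y)<\infty$ and
\begin{equation}\label{eq:grif}
G(x,y)G(y,z)\le G(x,z).
\end{equation}
If $K$ is finite, $x\in K$ and $y\notin K$, then for \emph{every} configuration $\omega$,
\begin{equation}\label{eq:lieb}
\sqrt{G(x,y)}\le\sum_{z\in\partial K}\sqrt{G^\omega_K(x,z)\,G(z,y)}.
\end{equation}
For all edges $e,f$,
\begin{equation}\label{eq:cov}
|\corr(e,f)|\le C\max_{x\in e,\,z\in f}\sqrt{G(x,z)G(z,x)}.
\end{equation}
For a linear statistic $X$ and real $a,a',t$,
\begin{equation}\label{eq:merge}
\sqrt{G(x,y;X\ge a)\,G(y,z;X\ge a')}\le\sqrt{G(x,z;X\ge a+a'-t)}+\sqrt{G(x,z)\,\mu(X>t)}.
\end{equation}
\end{proposition}

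All four remain true with $G_B$ in place of $G$, provided $G^\omega_K(x,z)$ is multiplied by $e^{B\cdot(z-x)}$. Inequality \eqref{eq:grif} is of Griffiths type, and \eqref{eq:lieb} is modelled on the inequalities of Simon \cite{Sim} and Lieb \cite{Lie}. The boundary condition $\omega$ in \eqref{eq:lieb} need not be related to $\mu$. This freedom will replace symmetry.

\begin{proposition}\label{prop:wulff}
The identity \eqref{eq:wulff} holds.
\end{proposition}

By \eqref{eq:grif}, moving $x$ or $y$ a bounded distance changes $G(x,y)$ by a bounded factor. Also $G_B(0,v)^k\le G_B(0,kv)$ for $v\in\LL$. Hence \eqref{eq:wulff} gives
\begin{equation}\label{eq:apriori}
\begin{aligned}
B\in\partial\sigma(s)&\ \Longrightarrow\ G_B(x,y)\le C,\\
B\in\operatorname{int}\partial\sigma(s)&\iff G_B(x,y)\le Ce^{-c|x-y|}.
\end{aligned}
\end{equation}

The next result is a finite-size criterion. Put $c_0=\min_z G_B([z],z)^{1/2}>0$. Since $G$ is an increasing limit of expectations of local functions, $c_0$ is lower semicontinuous in $(w,s,B)$.

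\begin{proposition}\label{prop:crit}
Let $B\in\partial\sigma(s)$. Suppose that for some finite $K\ni0$ and some probability measure $\nu$ on configurations,
\[
\sum_{z\in\partial K}e^{B\cdot z/2}\,\E_\nu\sqrt{G^\omega_K(0,z)}<c_0 .
\]
Then $B$ is an interior point of $\partial\sigma(s)$.
\end{proposition}

The last two propositions bound the same quantity in opposite directions.

\begin{proposition}\label{prop:lower}
There is an absolute constant $\kappa$ such that, if $\sigma$ has no cusp at $s$, then $G(0,v)G(v,0)\ge|v|^{-\kappa}$ for infinitely many $v\in\LL$.
\end{proposition}

\begin{proposition}\label{prop:upper}
For each $\kappa>0$ there is an $\alpha$, depending only on $\kappa$, such that condition (iv) implies $G(0,v)G(v,0)<|v|^{-\kappa}$ for all large $v\in\LL$.
\end{proposition}

\section{Discussion}

\subsection{Exponential and power law decay}\label{sec:proofmain}
\begin{proof}[Proof of Theorem \ref{thm:main}]
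By \eqref{eq:apriori}, (i) implies (ii). By \eqref{eq:cov}, (ii) implies (iii). Condition (iii) implies (iv), and by Lemma \ref{lem:field} it implies the last sentence of the theorem. Propositions \ref{prop:lower} and \ref{prop:upper} have not been used so far. Now take $\kappa$ from the former and $\alpha=\alpha(\kappa)$ from the latter. Together they show that (iv) implies (i).
\end{proof}

\subsection{Stability of facets}
\begin{proof}[Proof of Theorem \ref{thm:facet}]
The identity is Proposition \ref{prop:wulff}. Let $B\in\operatorname{int}\partial\sigma(s)$. We have $\E\sqrt{G^\omega_K(0,z)}\le\sqrt{G(0,z)}$. So by \eqref{eq:apriori}, the sum in Proposition \ref{prop:crit}, with $\nu=\mu$ and $K$ a large box, is less than $c_0/4$.

Let $s_n$ maximise $B\cdot s'-\sigma_n(s')$ over $s'$. As $\sigma_n\to\sigma$ uniformly, strict convexity gives $s_n\to s$. For large $n$ the criterion holds for $(w^{(n)},s_n,B)$, with the same $K$ and $\nu$. Thus $B\in\operatorname{int}\partial\sigma_n(s_n)$. Both $s_n$ and $s$ lie in $N^{-1}\Z^2$, so $s_n=s$ for large $n$.

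Compact subsets are handled by convexity. Conversely, limit points of the uniformly bounded sets $\partial\sigma_n(s)$ lie in $\partial\sigma(s)$. Hence the areas converge.
\end{proof}

\subsection{The rough-smooth boundary}
The phenomenon in \cite[Theorem 1]{JM} is now seen to be general. Suppose that there is a cusp at $s$, and fix $R$. If $s'\ne s$ is close enough to $s$, then by continuity $\mu_{s'}$ obeys the bound (iii), with $2C$ in place of $C$, up to distance $R$. At infinity it violates even (iv), since $s'\notin N^{-1}\Z^2$.

Two things are not proved here. First, our $\alpha$ is large, whereas rough dimer measures have exponent $2$. Second, at a slope in $N^{-1}\Z^2$ without a cusp we obtain slow decay, but we do not show that the height variance is unbounded. For the other slopes, roughness is known from \cite{She}.

\section{Switching inequalities}

We start from a four functions inequality in the spirit of Ahlswede and Daykin \cite{AD}. Halikias, Klartag and Slomka \cite{HKS} prove it under an additional monotonicity or exclusion hypothesis, which our maps need not satisfy. A proof is given in Section \ref{sec:tech}.

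\begin{lemma}\label{lem:four}
Let $t:\Z^m\to\Z^m$ be any map. Let $f_1,\dots,f_4\ge0$ be finitely supported functions with
\[
f_1(x)f_2(y)\le f_3\big(x-t(x-y)\big)\,f_4\big(y+t(x-y)\big)\qquad\text{for all }x,y.
\]
Then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.
\end{lemma}

\begin{lemma}\label{lem:switch}
Let $\cS,\cS'$ be sets of admissible flows on a finite graph with log-concave weights. For each $D\in\cS-\cS'$ choose a flow $\gamma=\gamma(D)$ with $\gamma_e$ between $0$ and $D_e$ for all $e$. Suppose that $(J-\gamma,J'+\gamma)\in\bigcup_i\cT_i\times\cT_i'$ whenever $J\in\cS$, $J'\in\cS'$ and $\gamma=\gamma(J-J')$. Then
\[
\sqrt{Z(\cS)Z(\cS')}\le\sum_i\sqrt{Z(\cT_i)Z(\cT'_i)}.
\]
\end{lemma}

\begin{proof}
Let $w(J)=\prod_ew_e(J_e)$. Log-concavity gives $w(J)w(J')\le w(J-\gamma)w(J'+\gamma)$. Discard the indices with $Z(\cT_i)Z(\cT_i')=0$ and put $\lambda_i=\sqrt{Z(\cT_i')/Z(\cT_i)}$. Apply Lemma \ref{lem:four} to
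\[
w1_{\cS},\qquad w1_{\cS'},\qquad \sum_i\lambda_iw1_{\cT_i},\qquad \sum_i\lambda_i^{-1}w1_{\cT'_i}.\qedhere
\]
\end{proof}

We call this \emph{switching} $\gamma$. A path is \emph{directed} if $D\ge1$ along each of its edges in the direction of travel. The set of vertices reached from $x$ by directed paths has non-positive net outflow. So if $\dv D(x)>0$, a simple directed path leads from $x$ to a vertex of negative divergence. Our $\gamma$ will always be the unit flow along a directed path or cycle, selected by a fixed rule from $D$.

\begin{lemma}\label{lem:limit}
The expectation $\E\,G^\omega_\Lambda(x,y;\cS)$ increases with $\Lambda$, and almost surely
\[
\liminf_nG^\omega_{\Lambda_n}(x,y;\cS)\ge G(x,y;\cS).
\]
If $G(x,y)<\infty$, then $G^\omega_{\Lambda_n}(x,y;\cS)\to G(x,y;\cS)$ in $L^1$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset\Lambda'$, and condition on $\omega$ off $E(\Lambda')$. By the Gibbs property, the conditional mean of $G^\omega_\Lambda$ is the part of $G^\omega_{\Lambda'}$ that comes from flows agreeing off $E(\Lambda)$ with some configuration. It is therefore at most $G^\omega_{\Lambda'}$. As $\Lambda'\uparrow\Z^2$ it tends to $\E\,G^\omega_\Lambda$, by tail triviality. This proves the first two claims. The third follows because the means converge.
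\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ineq}]
Fix $\Lambda$ and $\omega$, and write $\Omega(x,y)=\Omega^\omega_\Lambda(\delta_x-\delta_y)$ and $\Omega=\Omega^\omega_\Lambda(0)$.

For a pair in $\Omega(x,y)\times\Omega(y,z)$, only $y$ can have $\dv D<0$. Switching a directed path from $x$ to $y$ gives a pair in $\Omega\times\Omega(x,z)$. So \eqref{eq:grif} holds for $G^\omega_\Lambda$, and in fact on any finite graph. By Lemma \ref{lem:free}, $G(x,y)>0$ for neighbours, and by Lemma \ref{lem:limit} and Fatou's lemma the same follows for all $x,y$. Taking $z=x$ gives $G(x,y)G(y,x)\le1$, so $G$ is finite. By Lemma \ref{lem:limit}, it is now enough to work in finite volume.

The switch just described preserves $X(J)+X(J')$. If $X(J)\ge a$ and $X(J')\ge a'$, then either the new flow in $\Omega$ has $X>t$, or the new flow in $\Omega(x,z)$ has $X\ge a+a'-t$. This is \eqref{eq:merge}.

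Let $x\in K$ and $y\notin K$. For a pair in $\Omega(x,y)\times\Omega$, switch a directed path from $x$, stopped when it first leaves $K$. This gives
\begin{equation}\label{eq:simon}
\sqrt{G^\omega_\Lambda(x,y)}\le\sum_{z\in\partial K}\sqrt{G^\omega_\Lambda(x,z)\,G^\omega_\Lambda(z,y)}.
\end{equation}
The path uses only edges of $E(K)$, and its existence requires only that $\dv D=\delta_x$ on $K$. So for $K\subset\Lambda$ we may replace $\Omega$ by the restriction to $E(\Lambda)$ of $\Omega^{\omega'}_K(0)$, for any configuration $\omega'$. This gives \eqref{eq:lieb}.

For \eqref{eq:cov} we may assume that $e$ and $f$ are far apart. Switching a directed cycle through $e$ shows that
\[
\mu(J_e=j)\,\mu(J_e=j')\le\mu(J_e=j-1)\,\mu(J_e=j'+1)\qquad(j>j').
\]
So the support of $J_e$ is an interval. Put $P(j,k)=\mu(J_e=j,J_f=k)$, and let $\eta$ be the maximum in \eqref{eq:cov}. Consider pairs in $\Omega\times\Omega$ whose values on $(e,f)$ are $(j+1,k+1)$ and $(j,k)$. Take a directed cycle through $e$. If it does not use $f$, switch it. Otherwise switch its part from the tail of $e$ to the point where it enters $f$. We obtain
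\[
\sqrt{P(j+1,k+1)P(j,k)}\le\sqrt{P(j,k+1)P(j+1,k)}+2\eta .
\]
In the same way, this holds with the two products exchanged.

By tail triviality, $P(j,k)\ge c$ on the product of the two supports when $\dist(e,f)$ is large. Thus all adjacent cross-ratios of $P$ are $1+O(\eta)$, and then so are all its cross-ratios. Hence $P$ is within $O(\eta)$ of the product of its marginals.
\end{proof}

\section{The facet as a Wulff shape}

\begin{proof}[Proof of Proposition \ref{prop:wulff}]
Let $B\in\partial\sigma(s)$ and $v\in\LL$. On the torus $\Z^2/n\LL$ use the weights $w_e(j)e^{jB\cdot\vec e}$. Let $G_n(x,y)$ be the weight of the flows with divergence $\delta_x-\delta_y$, divided by that of the divergence-free flows. The finite graph form of \eqref{eq:grif} gives
\[
G_n(0,v)^n\le G_n(0,nv)=1 .
\]
As in Lemma \ref{lem:limit}, $G_n(0,v)$ is at least the torus expectation of the local function $e^{B\cdot v}G^\omega_\Lambda(0,v)$. Letting $n\to\infty$ and then $\Lambda\uparrow\Z^2$ gives $G_B(0,v)\le1$.

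Conversely, let $B$ belong to the right side of \eqref{eq:wulff}, so that $G_B\le C$. Take $\Lambda=\Lambda_n$. By Markov's inequality, with $\mu$-probability $1-O(1/n)$,
\begin{equation}\label{eq:typical}
G^\omega_\Lambda(x,y)\le Cn^3e^{-B\cdot(y-x)}\qquad\text{for all }x,y\in\partial\Lambda.
\end{equation}
Let $\omega'$ be any configuration. Then $Z(\Omega^{\omega'}_\Lambda(0))=Z(\Omega^\omega_\Lambda(m))$ for an $m$ supported on $\partial\Lambda$, with
\[
\sum_x|m(x)|=O(n),\qquad -\sum_xm(x)\,x=\sum_{e\in E(\Lambda)}(\omega'_e-\omega_e)\,\vec e .
\]
If $m(x)>0$, switch a directed path from $x$ for pairs in $\Omega^\omega_\Lambda(m)\times\Omega^\omega_\Lambda(0)$. This gives
\[
Z(\Omega^\omega_\Lambda(m))\le|\partial\Lambda|^2\max_{y:\,m(y)<0}Z(\Omega^\omega_\Lambda(m-\delta_x+\delta_y))\,G^\omega_\Lambda(x,y).
\]
Define $\Psi(\omega)=\log Z(\Omega^\omega_\Lambda(0))+\sum_{e\in E(\Lambda)}\omega_e\,B\cdot\vec e$. After $O(n)$ such steps, \eqref{eq:typical} yields $\Psi(\omega')\le\Psi(\omega)+O(n\log n)$. Since $\Psi=O(n^2)$, we get $\max\Psi\le\E\Psi+o(n^2)$.

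Every invariant $\nu$ satisfies $|\Lambda|(B\cdot s(\nu)-\mathfrak f(\nu))\le\E_\nu\Psi+o(n^2)$, with equality when $\nu$ is Gibbs. So $\mu$ minimises $\mathfrak f(\nu)-B\cdot s(\nu)$. This means that $B\in\partial\sigma(s)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
By \eqref{eq:grif}, $G_B(z,y)\le c_0^{-2}G_B(0,y-[z])$. Average \eqref{eq:lieb} over $\nu$. We find $\theta<1$ such that
\[
G_B(0,y)\le\theta\max_{z\in\partial K}G_B(0,y-[z])\qquad\text{for all }y\notin K.
\]
As $G_B$ is bounded, iteration gives exponential decay. Now use \eqref{eq:apriori}.
\end{proof}

\section{Lower bound on $G$ in the absence of a cusp}

Here we prove Proposition \ref{prop:lower}. The failure of the finite-size criterion supplies long steps of polynomial weight. Without symmetry the reversed steps could have far smaller weight, so the task is to close a loop exactly with a bounded number of steps.

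Assume that there is no cusp at $s$. Fix $B\in\partial\sigma(s)$ and put $d(x)=-\log G_B(0,x)$. Then $d$ is Lipschitz and bounded below, and it is non-negative and subadditive on $\LL$. Let $r$ be large and consider parallelograms
\[
K(m,\ell)=\{\xi\in\R^2:|\xi_1|\le r,\ |\xi_2-m\xi_1|\le\ell\},\qquad|m|\le10,\quad\tfrac12\sqrt{\log r}\le\ell\le r .
\]
We use the same letter for a parallelogram and its set of vertices of $\Z^2$. A \emph{$K$-step} is a vector $u\in\LL$ within distance $C_1$ of the boundary of $K$, where $C_1$ is a large constant independent of $r$. Its \emph{price} $p(u)\ge0$ is the minimum, over lattice paths from $0$ to $u$ in $2K$, of the maximum of $d$ along the path.

\begin{lemma}\label{lem:steps}
For large $r$ and each such $K$, there is a probability measure $q_K$ on $K$-steps with mean zero and mean price at most $10\log r$.
\end{lemma}

\begin{proof}
By linear programming duality it suffices to find, for every $b\in\R^2$, a $K$-step with $p(u)\le b\cdot u+10\log r$. Fix a small $\delta>0$.

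Suppose first that $B+b$ is at distance at least $\delta$ from $\partial\sigma(s)$. By \eqref{eq:wulff} and compactness, there is a vector $v$ in a fixed finite subset of $\LL$ with $d(v)<b\cdot v$. Let $u=kv$ be its first multiple outside $K$. Then $p(u)\le kd(v)+C\le b\cdot u+C$.

Otherwise, if $\delta$ is small, $B+b\in\partial\sigma(s')$ for some $s'\in U$ close to $s$. There is no cusp at $s'$, because cusps occur only in $N^{-1}\Z^2$ (Section \ref{sec:proofmain}) and there is none at $s$. Apply Proposition \ref{prop:crit} at the slope $s'$, but with $\nu=\mu_s$. It gives $z\in\partial K$ with
\begin{equation}\label{eq:exit}
e^{B\cdot z/2}\,\E\sqrt{G^\omega_K(0,z)}\ge c\,r^{-2}e^{-b\cdot z/2}.
\end{equation}
The left side is bounded, so $T=b\cdot z+9\log r$ is positive. Let $K'$ be the component of $0$ in $\{x\in K\cup\partial K:d(x)\le T\}$.

Suppose that $z\notin K'$. Use \eqref{eq:simon} in the domain $K$, with the cut $\partial K'$, and then the Cauchy--Schwarz inequality. The left side of \eqref{eq:exit} is at most
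\[
\sum_{x\in\partial K'\cap(K\cup\partial K)}\sqrt{G_B(0,x)G_B(x,z)}\le Cr^2e^{-T/2}.
\]
This contradicts \eqref{eq:exit} for large $r$. Hence $z\in K'$, and $u=[z]$ is the required step.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
We first find coordinates in which steps of small price point in all directions. Put $\ell_j=2^{-j}r$, $m_0=0$, $K_j=K(m_j,\ell_j)$ and $q_j=q_{K_j}$, where the $m_j$ are defined as follows.

After exchanging the axes if necessary, $\E_{q_0}u_1^2\ge r^2/4$. As long as $\E_{q_j}u_1^2\ge r^2/4$, set $m_{j+1}=\E_{q_j}u_1u_2/\E_{q_j}u_1^2$. The Cauchy--Schwarz inequality gives $|m_{j+1}-m_j|\le3\ell_j/r$, so all $|m_j|\le6$. Stop at the first $j$ for which $\ell_j\le\sqrt{\log r}$, or else $\E_{q_{j+1}}u_1^2<r^2/4$.

In the first case let $q'$ be uniform on $\pm(0,N\lceil\ell_j/N\rceil)$. These vectors have price $O(\sqrt{\log r})$. In the second case let $q'=q_{j+1}$.

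From now on use the Euclidean structure of the coordinates $\big(\xi_1/r,\ (\xi_2-m_{j+1}\xi_1)/\ell_j\big)$. All steps of $q_j$ and $q'$, together with their paths, lie in the disc of radius $9$. The second moment matrix of $q_j$ is diagonal, with first entry at least $1/4$. That of $q'$ has second diagonal entry at least $1/20$. Indeed, in the second case at least two thirds of the steps end near the slanted sides of $K_{j+1}$.

Thus the second moment matrix of $q=(q_j+q')/2$ has determinant at least $1/320$, and its least eigenvalue is at least an absolute constant $c_1$. As $q$ has mean zero, $\E_q(b\cdot u)_+\ge c_1/18$ for all unit vectors $b$.

Call a step \emph{cheap} if its price is at most $M\log r$. The other steps have mass at most $10/M$. For a large absolute $M$, each unit vector $b$ therefore has a cheap step with $b\cdot u\ge c_1/20$. So the convex hull of the cheap steps contains the disc of radius $c_1/20$. This has two consequences.
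\begin{itemize}
\item There are cheap steps $u,u'$ spanning an area bounded below by an absolute constant.
\item A point of norm at most $R$ is within distance $18$ of a sum of at most $20R/c_1$ cheap steps. To see this, write it as a non-negative combination of two cheap steps and round the coefficients down.
\end{itemize}

Concatenate $n$ translates of the path of $u$ into a curve $\Gamma:[0,n]\to\R^2$. Then $\Gamma(t)$ is within distance $18$ of $tu$, and $d\le nM\log r$ at the vertices of $\Gamma$. Define $\Gamma'$ from $u'$ in the same way. The map $(t,t')\mapsto\Gamma(t)+\Gamma'(t')$ is within distance $36$ of the linear map $tu+t'u'$. By Brouwer's theorem, for a large absolute $n$ its image contains the disc of radius $18$ about $n(u+u')/2$.

Now let $v\in\LL\cap K_j$. Choose a sum $a$ of an absolutely bounded number of cheap steps, within distance $18$ of $v-n(u+u')/2$. Then $v=a+\Gamma(t)+\Gamma'(t')$ for some $t,t'$. Rounding the last two terms to $\LL$ changes $d$ by $O(1)$. Hence $d(v)\le M'\log r$, with $M'$ absolute. Apply this to $\pm v$ for some $v$ with $v_1\ge r/2$, and let $r\to\infty$.
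\end{proof}

\section{Upper bound on $G$ when correlations decay fast}

Here we prove Proposition \ref{prop:upper}. Two steps $u,u'$ taken in the two possible orders have the same weight, but the areas they enclose differ by $u\wedge u'=u_1u_2'-u_2u_1'$. After closing the loop, one of the two orders produces an excess volume under the surface. Fast decay makes such an excess too unlikely.

Assume (iv). Suppose that $G(0,v)G(v,0)\ge|v|^{-\kappa}$ for a large $v\in\LL$. Fix $B\in\partial\sigma(s)$, and put $\rho=|v|/4$ and $\kappa'=4\kappa+13$. By \eqref{eq:wulff}, both $G_B(0,v)$ and $G_B(v,0)$ are at least $|v|^{-\kappa}$.

\subsection{The area statistic}
Let $P$ be a symmetric convex subset of $[-\rho,\rho]^2$ that contains $[-\sqrt\rho/3,\sqrt\rho/3]^2$. Suppose that its area is $O(n)$, where $n\ge\rho$, and put $t=n^{3/5}$. Let $\chi$ equal $1$ on $5P$ and $0$ off $6P$, and be affine in the gauge of $P$ in between. Define the one-form $A=\chi(\xi)\,\xi\wedge d\xi$ and the linear statistic
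\[
X(J)=\sum_e(J_e-\E J_e)\int_eA .
\]
For $a\in\LL\cap2P$ put $\psi_a(\xi)=\chi(\xi)\,a\wedge\xi$ and $A_a=A(\cdot+a)-A-d\psi_a$. Let $Y_a$ be the linear statistic of $A_a$. The form $A_a$ vanishes on $3P$, so $Y_a$ does not depend on the edges in $3P$.

Suppose that $\dv J=\delta_x-\delta_y$ with $x,y\in2P$, and let $J^a$ be $J$ translated by $a$. Summation by parts gives
\begin{equation}\label{eq:shift}
X(J^a)=X(J)+a\wedge(y-x)+Y_a(J).
\end{equation}

The forms $dA$ and $dA_a$ are supported in $8P$. By homogeneity of the gauge, their densities are bounded by an absolute constant. On configurations, Stokes' theorem gives $X=\sum_p\hat h(p)\int_pdA$, where $p$ runs over faces and $\hat h$ is the field of Lemma \ref{lem:field}. The same holds for $Y_a$. By Lemma \ref{lem:dev}, if $\alpha$ is large in terms of $\kappa$,
\begin{equation}\label{eq:small}
\mu(|X|>t)\le\rho^{-6\kappa'},\qquad\mu(|Y_a|>t)\le\rho^{-6\kappa'} .
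\end{equation}
In particular, the event $\cQ_P=\{|Y_a|\le t\text{ for all }a\in\LL\cap2P\}$ has probability $1-o(1)$.

Call $u\in\LL\cap2P$ a \emph{$P$-link} if, for some vertex $z\in2P$,
\[
G_B(0,z;\cQ_P)\ge\rho^{-\kappa-5},\qquad G_B(z,u;\cQ_P)\ge\rho^{-\kappa-5},\qquad G_B(u,0)\ge\rho^{-2\kappa-6}.
\]

\begin{lemma}\label{lem:area}
Any two $P$-links satisfy $|u\wedge u'|\le7t$.
\end{lemma}

\begin{proof}
Consider a closed chain $x_0,\dots,x_5=x_0$ with $G_B(x_{i-1},x_i;X\ge a_i)\ge\rho^{-\kappa'}$ for each $i$. Apply \eqref{eq:merge} four times. By \eqref{eq:apriori} and \eqref{eq:small}, its last term is each time less than half of its left side. Therefore
\[
\mu\Big(X\ge\sum a_i-4t\Big)\ge4^{-4}\rho^{-5\kappa'}>\mu(X>t),
\]
and so $\sum a_i\le5t$. The same holds for $-X$.

We have five pieces: two for $u$, two for $u'$, and the return from $u+u'$ to $0$. By \eqref{eq:grif} the return has weight at least $\rho^{-4\kappa-12}$. For each piece take a median of $X$ with respect to its weight, restricted to $\cQ_P$ for the first four pieces. Let $m$ be the sum of the five medians.

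Form the chain made of the pieces of $u$, the pieces of $u'$ translated by $u$, and the return. By \eqref{eq:shift} and the first paragraph, $|m+u\wedge u'|\le7t$. Exchanging $u$ and $u'$ gives $|m-u\wedge u'|\le7t$.
\end{proof}

\subsection{Construction of two links}
Let $K=P\cap\Z^2$. Let $\cQ$ be a local event of probability $1-o(1)$ that does not depend on the edges in $3P$. Integrate \eqref{eq:lieb} over $\omega\in\cQ$ and use Lemma \ref{lem:limit}. We get
\[
\tfrac12\sqrt{G_B(0,v)}\le\sum_{z\in\partial K}\sqrt{G_B(0,z;\cQ)\,G_B(z,v)} .
\]
So for some $z\in\partial K$, both factors on the right are at least $c\rho^{-\kappa-4}$. Passing through $v$, we obtain $G_B([z],0)\ge\rho^{-2\kappa-6}$.

Moreover $G_B(x,y;\cQ)\ge c$ whenever $x$ and $y$ are within a bounded distance of $K$ and of each other. Indeed, for a fixed $k$ the bounded function $G^\omega_{x+\Lambda_k}(x,y)$ has mean bounded below, and $\mu(\cQ)\to1$. Hence $[z]$ is a $P'$-link for each $P'\supset P$ as above with $\cQ\subset\cQ_{P'}$. For the same reason $(N,0)$ and $(0,N)$ are $P$-links.

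Apply this first to $P_1=[-\rho,\rho]^2$, with $n=\rho^2$ and $\cQ=\cQ_{P_1}$, and call the resulting vertex $z_1$. Then apply it to
\[
P_2=\{\xi\in P_1:|z_1\wedge\xi|\le\rho^{3/2}\},
\]
with $n=\rho^{3/2}$ and $\cQ=\cQ_{P_1}\cap\cQ_{P_2}$. This gives a vertex $z_2\notin P_2$.

If $|z_1\wedge z_2|>\rho^{3/2}$, then $[z_1]$ and $[z_2]$ are $P_1$-links spanning an area at least $\rho^{3/2}/2$, while $t=\rho^{6/5}$. Otherwise $|z_2|>\rho$. Then $[z_2]$ and one of $(N,0)$, $(0,N)$ are $P_2$-links spanning an area at least $\rho/2$, while $t=\rho^{9/10}$. For large $\rho$ both cases contradict Lemma \ref{lem:area}. This proves Proposition \ref{prop:upper}.\qed

\section{Some technical lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma \ref{lem:four}]
For finitely supported $F,H\ge0$, write $F\prec H$ if there is a map $\tau$ with
\[
F(x)F(y)\le H(x-\tau(x+y))\,H(y-\tau(x+y))\qquad\text{for all }x,y .
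\]
As in \cite{HKS}, fix $z$ and put $F(x)=f_1(x)f_2(z-x)$ and $H(x)=f_3(x)f_4(z-x)$. The pairs $(x,z-y)$ and $(y,z-x)$ have the same difference. Multiplying the hypothesis at these two pairs gives $F\prec H$, with $\tau=t(\cdot-z)$. Summing over $z$, it is enough to show that $F\prec H$ implies $\sum F\le\sum H$.

We use induction on the size of the support of $F$, the empty case being trivial. Taking $x=y$ gives $\max F\le\max H$. After multiplying $H$ by $1+\eps$, we may assume that this is strict.

For $u\in\Z^m$ put $F_u(x)=F(x)F(x+u)$, and define $H_u$ likewise. The pairs $(x,y+u)$ and $(x+u,y)$ have the same sum, so $F_u\prec H_u$. If $u\ne0$, the support of $F_u$ is smaller than that of $F$, and so $\sum F_u\le\sum H_u$. Summing over $u\neq0$,
\[
\Big(\sum F\Big)^2-\sum F^2\le\Big(\sum H\Big)^2-\sum H^2 .
\]
Thus $\sum F^2\le\sum H^2$ implies $\sum F\le\sum H$. The same applies to the pair $F^{2^j}\prec H^{2^j}$. For large $j$ we have $\sum F^{2^j}\le\sum H^{2^j}$, because $\max F<\max H$. Descending in $j$ completes the proof.
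\end{proof}

\begin{lemma}\label{lem:free}
For every edge, $\mu(J_e<b_e)>0$ and $\mu(J_e>a_e)>0$.
\end{lemma}

\begin{proof}
Let $h^*$ be the height function of a real flow $J^*$ of slope $s$, as in the definition of $U$. Let $\Delta(p)$ be the distance from the face $p$ to the pair of faces next to $e$. For small $\eps$ and any real $\theta$, the two functions $\lfloor h^*+\theta\pm\eps\Delta\rfloor$ are admissible height functions.

By the ergodic theorem, $h-h^*=o(\Delta)$ almost surely. The pointwise median of $h$ and these two functions is admissible. It equals $h$ off a finite set, and it equals $\lfloor h^*+\theta\rfloor$ next to $e$. By the Gibbs property, its flow through $e$ is a value that $J_e$ takes with positive probability. The average of this value over $\theta\in[0,1]$ is $J^*_e\in(a_e,b_e)$.
\end{proof}

\begin{lemma}\label{lem:field}
Assume (iv) with $\alpha>2$. Then $s\in N^{-1}\Z^2$, and $J-\E J$ is the gradient of a centred, $\LL$-stationary, positively associated field $\hat h$ with
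\[
0\le\Cov(\hat h(p),\hat h(q))\le C(1+|p-q|)^{2-\alpha}.
\]
Under (iii) this covariance decays exponentially.
\end{lemma}

\begin{proof}
From the faces $p$ and $q$ draw dual rays in two opposite coordinate directions. Let $\Sigma(p,q)$ be the absolutely convergent double sum of the covariances of the height increments along the two rays.

Turning one ray through a right angle, to a direction different from that of the other ray, does not change the sum. Indeed, truncate the rays at distance $n$, and join the old ray to the new one by a path of length $O(n)$ at distance of order $n$ from the other ray. The error is $O(n^{2-\alpha})$. So we may let the rays point away from each other, which gives $|\Sigma(p,q)|\le C(1+|p-q|)^{2-\alpha}$. Under (iii) it gives an exponential bound. Joining parallel rays far away shows in the same manner that
\[
\Cov\big(h(p)-h(p'),\,h(q)-h(q')\big)=\Sigma(p,q)-\Sigma(p',q)-\Sigma(p,q')+\Sigma(p',q').
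\]
Subtract from $h(p)$ the average of $h$ over a box of side $n$, and centre the result. By the last display this converges in $L^2$ to a stationary field $\hat h$ with covariance $\Sigma$.

Changing finitely many heights changes $\hat h$ by the same amounts. So, given the flow off $E(\Lambda_n)$, the field $\hat h$ has fixed boundary values and convex nearest-neighbour interactions. It is then positively associated by \cite{FKG}, and tail triviality carries this over to $\mu$.

Finally, $\hat h(p)$ modulo $1$ is tail measurable, hence constant, and by stationarity it is $\LL$-periodic in $p$. So $\E[h(p+v)-h(p)]\in\Z$ for $v\in\LL$, which means that $Ns\in\Z^2$.
\end{proof}

\begin{lemma}\label{lem:dev}
For each $\beta$ there is an $\alpha$, depending only on $\beta$, such that (iv) implies the following. Let $C_0$ be fixed and $n$ large. If $\varphi$ is supported on at most $C_0n$ faces and $|\varphi|\le C_0$, then
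\[
\mu\Big(\Big|\sum_p\varphi(p)\hat h(p)\Big|>n^{3/5}\Big)\le n^{-\beta}.
\]
\end{lemma}

\begin{proof}
We use Newman's covariance inequality for associated variables \cite{New}, in the form given in \cite[Chapter 1]{BS}. If $F$ and $F'$ have Lipschitz constants $L_p$ and $L'_p$ in the variable $\hat h(p)$, then
\begin{equation}\label{eq:newman}
|\Cov(F,F')|\le\sum_{p,q}L_pL'_q\Cov(\hat h(p),\hat h(q)).
\end{equation}

The increments of $\hat h$ are bounded. So for large $\lambda$, the event $|\hat h(p)|\ge\lambda$ forces $|\hat h|\ge\lambda/2$ at $\lceil\alpha\rceil$ prescribed faces with mutual distances at least $c\lambda$. Apply \eqref{eq:newman} to Lipschitz cut-offs at these faces, and Chebyshev's inequality to each factor. This gives $\mu(|\hat h(p)|\ge\lambda)\le C\lambda^{2-\alpha}$.

Take $\lambda=n^{1/50}$. Let $V_p$ be $\hat h(p)$, truncated to $[-\lambda,\lambda]$ and then centred. For $\alpha\ge54$, the sums $\sum\varphi\hat h$ and $\sum\varphi V$ differ by $o(1)$ outside an event of probability $Cn\lambda^{2-\alpha}$.

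Expand $\E(\sum\varphi V)^{2k}$ as a sum over tuples of faces. There are at most $C(n\lambda^2)^k$ tuples in which each entry is within distance $\lambda$ of another, and each contributes at most $C\lambda^{2k}$. Every other tuple has an isolated entry, and by \eqref{eq:newman} it contributes at most $C\lambda^{2k+2-\alpha}$. By Markov's inequality, the probability in the lemma is at most
\[
C\big(n^{1-(\alpha-2)/50}+n^{-3k/25}+n^{k-(\alpha-2)/50}\big).
\]
Choose $k$ large in terms of $\beta$, and then $\alpha$ large in terms of $k$ and $\beta$.
\end{proof}

\begin{thebibliography}{GMRT}
\bibitem[AD]{AD} R. Ahlswede and D. E. Daykin, An inequality for the weights of two families of sets, their unions and intersections, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 183--185.
\bibitem[BS]{BS} A. Bulinski and A. Shashkin, \emph{Limit theorems for associated random fields and related systems}, World Scientific, 2007.
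\bibitem[vEL]{vEL} D. van Engelenburg and M. Lis, An elementary proof of phase transition in the planar XY model, arXiv:2110.09465.
\bibitem[FKG]{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, Correlation inequalities on some partially ordered sets, \emph{Comm. Math. Phys.} 22 (1971), 89--103.
\bibitem[FS]{FS} J. Fr\"ohlich and T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, \emph{Comm. Math. Phys.} 81 (1981), 527--602.
\bibitem[GMRT]{GMRT} A. Giuliani, V. Mastropietro, B. Renzi and F. Toninelli, Rough-to-frozen transition in non-integrable dimer models, arXiv:2611.05516.
\bibitem[HKS]{HKS} D. Halikias, B. Klartag and B. A. Slomka, Discrete variants of Brunn--Minkowski type inequalities, arXiv:1911.04392.
\bibitem[JM]{JM} K. Johansson and S. Mason, Dimer-dimer correlations at the rough-smooth boundary, arXiv:2110.14505.
\bibitem[KOS]{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, \emph{Ann. of Math.} 163 (2006), 1019--1056.
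\bibitem[La1]{Lam} P. Lammers, A dichotomy theory for the height functions of the BKT transition, arXiv:2211.14365.
\bibitem[La2]{Lam2} P. Lammers, Bijecting the BKT transition, arXiv:2301.06905.
\bibitem[Lie]{Lie} E. H. Lieb, A refinement of Simon's correlation inequality, \emph{Comm. Math. Phys.} 77 (1980), 127--135.
\bibitem[New]{New} C. M. Newman, Normal fluctuations and the FKG inequalities, \emph{Comm. Math. Phys.} 74 (1980), 119--128.
\bibitem[She]{She} S. Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005), arXiv:math/0304049.
\bibitem[Sim]{Sim} B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, \emph{Comm. Math. Phys.} 77 (1980), 111--126.
\end{thebibliography}
\end{document}
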